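# From Treewidth to the Degree of Irrationality

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this paper, we extend the treewidth lower bound for gonality to algebraic varieties of any dimension. For every prime power $n$, we show that the $n$-th symmetric power of a very general curve of genus $g$ has degree of irrationality at least $c_n(g/\log g)^n$. This is optimal up to the logarithmic factor. We also show that the degree of irrationality grows linearly with the volume in towers of $p$-adically uniformized ball quotients with large residue field.

## 1 Introduction

In this paper, we carry the connection between treewidth and gonality over from curves to higher dimensions. As our main application, we determine the growth exponent of the degree of irrationality for the symmetric square of a very general curve, and for every symmetric power whose order is a prime power.

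Treewidth measures how far a graph is from being a tree. Seymour and Thomas [28] characterized it by brambles. Van Dobben de Bruyn and Gijswijt [16] used this to prove that treewidth is a lower bound for the divisorial gonality of a graph. Bodlaender, van Dobben de Bruyn, Gijswijt and Smit [10] then gave a constructive proof, and showed how a harmonic morphism to a tree yields a tree decomposition. Through Baker's specialization lemma [3], these results apply to algebraic curves: the gonality of a curve is at least the treewidth of the dual graph of a semistable degeneration.

The counterpart of gonality for a variety $X$ of dimension $n$ is the *degree of irrationality* $\operatorname{irr}(X)$, the least degree of a dominant rational map $X\dashrightarrow\mathbb P^n$. It goes back to Moh and Heinzer [24]; see [6] and the survey [12]. Good lower bounds are scarce, and symmetric powers of curves are a standard test case. For a very general complex curve $C$ of genus $g$, Bastianelli [5] proved that
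$$g-1\le \operatorname{irr}(\operatorname{Sym}^2C)\le \operatorname{gon}(C)^2\approx g^2/4 .$$
In general, $\operatorname{irr}(\operatorname{Sym}^nC)\le\operatorname{gon}(C)^n$, while all lower bounds that we are aware of are at most linear in $g$. Recent work on symmetric squares can be found in [22]. For products of two curves, sharp results are known when the genus is large compared to the gonality [13].

We show that the upper bound has the right exponent. If $n$ is a prime power, then
$$\operatorname{irr}(\operatorname{Sym}^nC)\ge c_n\,(g/\log g)^n$$
for a very general curve $C$ (Theorem 2). We do not remove the logarithm, and our proof does not cover other values of $n$.

A second test case is given by towers of covers. Abramovich [1] showed that the gonality of modular curves is linear in the volume, and Cornelissen, Kato and Kool [14] obtained a version for Drinfeld modular curves by means of graphs. In higher dimensions, Brunebarbe [11] showed that the gonality of curves in congruence covers tends to infinity. We define brambles of dimension $n$ and prove that their order is a lower bound for $\operatorname{irr}$ (Theorem 3). This gives linear growth, in every dimension $n\ge2$, for varieties uniformized by Drinfeld's space over a local field with large residue field (Theorem 4).

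In both results, the tree is replaced by a contractible space of dimension $n$, and we show that a map from the dual complex to such a space has a large fibre. The closest earlier statement of this kind is Gromov's overlap theorem [21], which concerns maps to manifolds [17]. Our targets branch, and we use fixed point arguments instead. We also borrow the Borsuk–Ulam argument of Özaydin and Volovikov [27, 30], the constraint method of Gromov and of Blagojević, Frick and Ziegler [21, 9], and Garland's vanishing argument [20].

Section 2 contains the background. Symmetric powers are treated in Section 3, and the case $n=2$ is illustrated in Section 4. In Section 5, we turn to brambles and ball quotients.

## 2 Preliminaries

### 2.1 Contractible spaces

All complexes are finite, and all maps between spaces are continuous. A *contractible $n$-space* is a contractible compact Hausdorff space of covering dimension at most $n$. A map from a subcomplex of a cell complex to a contractible space always extends to the whole complex. For a vertex $i$ of a simplicial complex, $\operatorname{st}(i)$ denotes its open star.

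**Lemma 1.** *Let $\mathcal U$ be an open cover of a contractible $n$-space $Y$. There are a simplicial complex $N$ of dimension at most $n$, a map $h:Y\to N$, and a set $U_i\in\mathcal U$ for each vertex $i$ of $N$, such that $h^{-1}(\operatorname{st}(i))\subseteq U_i$.*

*Proof.* Take a finite open refinement of $\mathcal U$ in which no point lies in more than $n+1$ sets. Let $N$ be its nerve, and define $h$ by a subordinate partition of unity. ∎

### 2.2 Skeleta and the degree of irrationality

The degree of irrationality is always taken over an algebraically closed field. It cannot increase when this field is enlarged.

Let $K$ be an algebraically closed field, complete for a nontrivial non-archimedean absolute value, and let $X$ be an irreducible projective variety over $K$. We write $X^{\mathrm{val}}$ for the set of absolute values on $K(X)$ that extend the one on $K$, with the topology of pointwise convergence. It is a subspace of the Berkovich space $X^{\mathrm{an}}$. We need two results of Berkovich.

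- **(B1)** The space $(\mathbb P^n_K)^{\mathrm{an}}$ is a contractible $n$-space [7, Theorems 3.2.6 and 6.1.5].
- **(B2)** Suppose that $X$ is defined over a complete discretely valued subfield of $K$, and has a strictly semistable model there with geometrically connected strata. Then the dual complex of the special fibre embeds in $X^{\mathrm{val}}$, as the *skeleton* of the model. If $X$ is a curve with dual graph $G$, then the skeleton of the $n$-th power of the model is a copy of $G^n$ in $(X^n)^{\mathrm{val}}$, on which $S_n$ acts by permuting coordinates [8, Section 5].

**Lemma 2.** *Let $\varphi:X\dashrightarrow\mathbb P^n$ be dominant of degree $\delta$, and let $\Delta\subseteq X^{\mathrm{val}}$ be a subspace. Then there is a map $f$ from $\Delta$ to a contractible $n$-space whose fibres have at most $\delta$ points. It is invariant under all automorphisms of $X$ that preserve $\Delta$ and $\varphi$.*

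*Proof.* Restrict absolute values from $K(X)$ to $K(\mathbb P^n)$. This defines a map to $(\mathbb P^n_K)^{\mathrm{an}}$ with the stated invariance. An absolute value has at most $\delta$ extensions to a field extension of degree $\delta$. Now use (B1). ∎

We call a complex curve of genus $g$ *very general* if it lies on no proper subvariety of $\mathcal M_g$ defined over $\overline{\mathbb Q}$. The following standard fact lets us prescribe its degeneration.

**Lemma 3.** *Let $G$ be a connected loopless multigraph with minimum degree at least $3$ and first Betti number $g$. Let $C$ be a very general curve of genus $g$, and let $K$ be the completed algebraic closure of $\mathbb C((t))$. There is a field embedding $\mathbb C\to K$ for which $C_K$ has a model as in (B2) with dual graph $G$.*

*Proof.* Take a stable curve over $\overline{\mathbb Q}$ with rational components and dual graph $G$. Its universal deformation has base ring $\overline{\mathbb Q}[[t_1,\dots,t_{3g-3}]]$, and each node has local equation $uv=t_i$ for its own $i$ [15]. Substitute $t_i=c_it$, where the $c_i\in\mathbb C$ are algebraically independent. We obtain a strictly semistable model with dual graph $G$ of a curve $C'$ over $\mathbb C((t))$.

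The substitution is injective on the base ring, so the moduli point of $C'$ gives an embedding $\overline{\mathbb Q}(\mathcal M_g)\to K$. The moduli point of $C$ gives an embedding $\overline{\mathbb Q}(\mathcal M_g)\to\mathbb C$. The field $K$ is algebraically closed and has the cardinality of $\mathbb C$, so some embedding $\mathbb C\to K$ is compatible with these two. For this embedding, $C_K\cong C'_K$. ∎

### 2.3 Deleted products and fixed points

Let $\Sigma$ be a simplex with $r\ge n$ vertices. Its *deleted product* $\Sigma^{[n]}\subseteq\Sigma^n$ is the cell complex formed by the products of $n$ pairwise disjoint faces. The group $S_n$ acts freely on its cells. Bárány, Shlosman and Szűcs [4] showed that $\Sigma^{[n]}$ is $(r-n-1)$-connected.

Let $n=p^a\ge 2$ with $p$ prime. We regard $H=(\mathbb Z/p)^a$ as a subgroup of $S_n$ through its regular action. It acts on $W=\mathbb R^n/\mathbb R\mathbf 1$ by permuting coordinates. Let $E$ be the join of $n$ copies of $H$. This is an $(n-2)$-connected complex of dimension $n-1$ with a free $H$-action.

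The next lemma combines Brouwer's theorem with the argument of [27, 30].

**Lemma 4.** *Let $N$ be a simplicial complex with trivial $H$-action, let $Y$ be contractible, and let $h:Y\to N$ be a map. Suppose that $\Phi:N\times E\to Y$ is $H$-invariant and $\psi:N\times E\to W$ is $H$-equivariant. Then there is a point $(z,e)$ with $h(\Phi(z,e))=z$ and $\psi(z,e)=0$.*

*Proof.* Embed $N$ piecewise linearly in the interior of a cube $D\subset\mathbb R^d$ centred at the origin. Put $\bar E=E/H$. As $Y$ is contractible, $\Phi$ extends from $N\times\bar E$ to $D\times\bar E$. Extend $\psi$ to $D\times E$ by Tietze's theorem, and average over $H$ to keep it equivariant.

Let $\mathcal W$ be the vector bundle $(E\times W)/H$ over $\bar E$. Then
$$(z,e)\mapsto\big(z-h(\Phi(z,e)),\ \psi(z,e)\big)$$
is a section of $\mathbb R^d\oplus\mathcal W$ over $D\times\bar E$. On $\partial D\times\bar E$, the linear homotopy from this section to $(z,0)$ has no zeros. Hence its relative Euler class with coefficients in $\mathbb F_p$ is the product of a generator of $H^d(D,\partial D)$ and the Euler class of $\mathcal W$. (For odd $p$, the bundle is orientable.)

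The representation $W$ is a sum of nontrivial irreducible real representations of $H$. Its Euler class in $H^{n-1}(BH;\mathbb F_p)$ is therefore a product of nonzero linear forms in a polynomial subring, and is nonzero. Since $E$ is $(n-2)$-connected, the map $H^{n-1}(BH)\to H^{n-1}(\bar E)$ is injective. So the relative Euler class is nonzero, and the section has a zero $(z,e)$. Here $z=h(\Phi(z,e))$ lies in $N$. ∎

## 3 Construction of a large fibre

In this section, we show that every symmetric map from the $n$-th power of a de Bruijn graph to a contractible $n$-space has a large fibre. Throughout, $n\ge2$ is a prime power.

Let $k\ge2$ and $m=2^k$. The vertices of the *de Bruijn graph* $G$ are the binary words of length $k$. Each word $w_1\cdots w_k$ has an edge to $w_2\cdots w_k0$ and an edge to $w_2\cdots w_k1$, and we delete the two loops. Thus $G$ has $m$ vertices and $2m-2$ edges.

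For words $u$ and $v$, let $\gamma(u,v)$ be the walk from $u$ to $v$ that shifts in the letters of $v$ one at a time, standing still in place of a loop. If $u$ and $v$ are independent and uniform, then each of the $k+1$ words on this walk is uniform. A walk that contains an interior point of an edge contains both ends of that edge. So every point of $G$ lies on $\gamma(u,v)$ with probability at most $(k+1)/m$.

Let $Y$ be a contractible $n$-space, and let $f:G^n\to Y$ be an $S_n$-invariant map whose fibres have at most $\delta$ points. Put
$$\pi=\big(3n(n+1)\big)^{2n}\,\delta\,\Big(\frac{k+1}{m}\Big)^n .$$
Our aim is to prove that $(n+1)!\,\pi\ge1$.

Consider a family $x=(x_a)_{a\in A}$ of vertices of $G$. For $a\ne b$, let $\gamma_x(a,b)$ be the image of the walk $\gamma(x_a,x_b)$, and put $\gamma_x(a,a)=\{x_a\}$.

**Definition 1.** The family $x$ *misses* a point $y\in Y$ if
$$\gamma_x(a_1,b_1)\times\dots\times\gamma_x(a_n,b_n)$$
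is disjoint from $f^{-1}(y)$ whenever the sets $\{a_1,b_1\},\dots,\{a_n,b_n\}\subseteq A$ are pairwise disjoint.

If a family misses $y$, then so do its subfamilies.

**Lemma 5.** *Let $y\in Y$. A family of $3n(n+1)$ independent uniform vertices fails to miss $y$ with probability at most $\pi$.*

*Proof.* There are at most $(3n(n+1))^{2n}$ choices for the indices $a_l,b_l$, and at most $\delta$ points in $f^{-1}(y)$. Fix one of each. The $n$ factors of the product depend on disjoint sets of vertices, so they are independent. Each contains the corresponding coordinate of the point with probability at most $(k+1)/m$. ∎

A *block* is a family of $3n$ vertices of $G$. A *flag* in a simplicial complex is a chain of simplices $\rho_0\subset\dots\subset\rho_r$ with $\dim\rho_l=l$. The next lemma holds regardless of the size and the vertex degrees of $N$, over which we have no control.

**Lemma 6.** *Let $N$ be a simplicial complex of dimension at most $n$, with a point $y_i\in Y$ for each vertex $i$. If $(n+1)!\,\pi<1$, then we can assign a block to each simplex of $N$ such that, for every flag $\{i\}=\rho_0\subset\dots\subset\rho_r$, the blocks of $\rho_0,\dots,\rho_r$ together miss $y_i$.*

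*Proof.* Suppose that the blocks of such a flag have been chosen. Append $n-r$ independent uniform blocks, and define the *risk* of the flag as the probability that the resulting family fails to miss $y_i$.

We choose blocks in order of increasing dimension. We maintain that, for each simplex $\tau$ of dimension $r$, the flags ending in $\tau$ have total risk at most $(r+1)!\,\pi$. Let the block of $\tau$ be uniform. If $r=0$, the expected risk is at most $\pi$ by Lemma 5. If $r\ge1$, the expected risk of a flag ending in $\tau$ equals the risk of that flag with $\tau$ removed. Summing over the $r+1$ facets of $\tau$, the expected total is at most $(r+1)\,r!\,\pi$. In both cases, some block attains at most the expectation.

In the end, every flag has risk less than $1$. Its blocks thus form a subfamily of a family that misses $y_i$. ∎

*Construction of a fixed point.* Suppose for contradiction that $(n+1)!\,\pi<1$. We proceed in three steps.

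**I. The nerve.** For $y\in Y$, let $L_y$ be the union of the closed cells of $G^n$ that are disjoint from $f^{-1}(y)$. Then $Y\setminus f(L_y)$ is an open set containing $y$. Apply Lemma 1 to these sets. We obtain $N$, a map $h:Y\to N$, and points $y_i$ with
$$h(f(L_{y_i}))\cap\operatorname{st}(i)=\emptyset\quad\text{for each vertex }i\text{ of }N.\tag{1}$$
Choose blocks as in Lemma 6. Together they form a family $x$ indexed by the set
$$A=\{\text{simplices of }N\}\times\{1,\dots,3n\}.$$

**II. Extending $f$.** Order $A$, and let $\Sigma$ be the simplex with vertex set $A$. Map the 1-skeleton of $\Sigma$ to $G$, sending a vertex $a$ to $x_a$ and an edge $ab$ with $a<b$ along $\gamma(x_a,x_b)$. Apply this map in each coordinate, and compose with $f$. This gives an $S_n$-invariant map to $Y$ from the subcomplex of $\Sigma^{[n]}$ in which all factors are vertices or edges. Since $Y$ is contractible, we can extend it over the cell complex $\Sigma^{[n]}/S_n$. We obtain an invariant map $\bar f:\Sigma^{[n]}\to Y$.

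**III. Mapping back.** A simplex $\sigma$ of the barycentric subdivision of $N$ is a chain of simplices of $N$. Let $\Sigma_\sigma$ be the face of $\Sigma$ spanned by the indices that belong to the simplices in this chain. It has at least $3n$ vertices, so the $(2n-1)$-skeleton $Z_\sigma$ of $\Sigma_\sigma^{[n]}$ is $(2n-2)$-connected. Each $Z_\sigma$ is $H$-invariant, and $Z_{\sigma'}\subseteq Z_\sigma$ for $\sigma'\subseteq\sigma$.

The complex $N\times E$ has dimension at most $2n-1$, and $H$ acts freely on its cells. By induction on the dimension, extending over one cell in each orbit, we obtain an $H$-equivariant map
$$s=(s_1,\dots,s_n):N\times E\to\Sigma^{[n]}\quad\text{with}\quad s(\sigma\times E)\subseteq Z_\sigma\text{ for all }\sigma .$$

Let $d(u)$ be the distance from $u\in\Sigma$ to the 1-skeleton of $\Sigma$. Apply Lemma 4 to
$$\Phi=\bar f\circ s,\qquad \psi=(d\circ s_1,\dots,d\circ s_n)\bmod\mathbb R\mathbf 1 .$$
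We find $(z,e)$ such that $h(\bar f(s(z,e)))=z$ and the $n$ numbers $d(s_l(z,e))$ are equal.

Let $\sigma$ be the simplex of the barycentric subdivision that has $z$ in its relative interior. The point $s(z,e)$ lies in a cell of dimension at most $2n-1$, so one of the $n$ factors of this cell has dimension at most $1$. Hence one of the numbers $d(s_l(z,e))$ is zero, and therefore all are. The coordinates of $s(z,e)$ thus lie in pairwise disjoint vertices or edges of $\Sigma_\sigma$. By Step II, $\bar f(s(z,e))=f(w)$ for a point $w$ in a product
$$P=\gamma_x(a_1,b_1)\times\dots\times\gamma_x(a_n,b_n),$$
where the $\{a_l,b_l\}$ are pairwise disjoint sets of vertices of $\Sigma_\sigma$.

Refine the chain $\sigma$ to a flag $\{i\}=\rho_0\subset\dots\subset\rho_r$ with the same largest simplex. By Lemma 6, $P$ is disjoint from $f^{-1}(y_i)$. As $P$ is a union of closed cells, we have $w\in L_{y_i}$. On the other hand, $h(f(w))=z$ lies in the relative interior of $\rho_r$, and hence in $\operatorname{st}(i)$. This contradicts (1), and we have proved the following.

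**Theorem 1.** *Let $n\ge2$ be a prime power, and let $G$ be the de Bruijn graph on $m=2^k$ vertices. Every $S_n$-invariant map from $G^n$ to a contractible $n$-space has a fibre with at least*
$$\frac{1}{(n+1)!\,(3n(n+1))^{2n}}\Big(\frac m{k+1}\Big)^n$$
*points.*

**Theorem 2.** *For every prime power $n\ge2$ there is a constant $c_n>0$ such that every very general complex curve $C$ of genus $g\ge4$ satisfies*
$$c_n\Big(\frac g{\log g}\Big)^n\le\operatorname{irr}(\operatorname{Sym}^nC)\le\Big(\frac{g+3}2\Big)^n .$$

*Proof.* There is a map $C\to\mathbb P^1$ of degree at most $(g+3)/2$. Its $n$-th symmetric power maps to $\operatorname{Sym}^n\mathbb P^1=\mathbb P^n$, which gives the upper bound.

Let $k=\lfloor\log_2g\rfloor$, so that $g/2<m\le g$. The graph $G$ has first Betti number $m-1$. Its two constant words have degree $2$, and all other vertices have degree $4$. Add $g-m+1\ge1$ parallel edges between the constant words, and apply Lemma 3 to the resulting graph. By (B2), $G^n$ embeds $S_n$-equivariantly in $(C_K^n)^{\mathrm{val}}$.

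A map $\operatorname{Sym}^nC\dashrightarrow\mathbb P^n$ of minimum degree gives an $S_n$-invariant map $C_K^n\dashrightarrow\mathbb P^n$ of degree $n!\operatorname{irr}(\operatorname{Sym}^nC)$. By Lemma 2, this degree is at least the number in Theorem 1. Finally, $m/(k+1)\ge g/(2+2\log_2g)$. ∎

## 4 An example

We look more closely at $n=2$. The group $H$ has order two, $E$ is a circle with the antipodal action, and $W$ is a line on which $H$ acts by a sign. The complex $N\times E$ has dimension at most three, so the two coordinates of $s$ cannot both leave the 1-skeleton of $\Sigma$. Going halfway round $E$ interchanges the coordinates, and Lemma 4 finds a fixed point at which neither has left. With $k=\lfloor\log_2g\rfloor$, the bound reads
$$\operatorname{irr}(\operatorname{Sym}^2C)\ge\frac{4^k}{12\cdot18^4\,(k+1)^2}.$$
We have made no attempt to optimize the constant.

The symmetry cannot be dropped from Theorem 1. Let $\ell:G\to[0,1]$ be linear on edges and injective on vertices. Let $Y$ be the cylinder $G\times[0,1]$ with a cone attached along $G\times\{0\}$. This is a contractible 2-space. The map $G^2\to Y$ given by $(u,v)\mapsto(u,\ell(v))$ has fibres of at most $2m-2$ points. It is the analogue of a map $C\times C\to C\times\mathbb P^1$. In particular, our argument gives no superlinear bound for $\operatorname{irr}(C\times C)$.

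## 5 Other varieties

### 5.1 Brambles in higher dimensions

When the dual complex has little homology below its top dimension, no symmetry is needed.

**Definition 2.** An *$n$-bramble* in a simplicial complex $\Delta$ is a nonempty family $\mathcal B$ of nonempty subcomplexes such that
$$\widetilde H_{j-1}(B_0\cup\dots\cup B_j;\mathbb Q)=0$$
for all $1\le j\le n$ and all $B_0,\dots,B_j\in\mathcal B$, not necessarily distinct. Its *order* is the least size of a set of points of $\Delta$ that meets every member.

For $n=1$, the members are connected and pairwise intersecting. These are the strict brambles, which are used to bound the gonality of graphs in [2]. The next lemma is of Helly type; compare [25] for subsets of Euclidean space.

**Lemma 7.** *Let $\mathcal B$ be an $n$-bramble in $\Delta$, and let $f$ be a map from $\Delta$ to a contractible $n$-space $Y$. Then some fibre of $f$ meets every member of $\mathcal B$.*

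*Proof.* Otherwise, the sets $Y\setminus f(B)$ with $B\in\mathcal B$ cover $Y$. Lemma 1 gives $N$, $h$ and members $B_i$ such that $h(f(B_i))$ avoids $\operatorname{st}(i)$. Subdivide $\Delta$, and let $\phi:\Delta\to N$ be a simplicial approximation of $h\circ f$. Then $\phi(B_i)$ also avoids $\operatorname{st}(i)$.

We define a rational chain map $s:C_*(N)\to C_*(\Delta)$ such that $s(\sigma)$ is supported on $\bigcup_{i\in\sigma}B_i$. Send each vertex $i$ to a vertex of $B_i$. If $\sigma$ has dimension $j\ge1$, then $s(\partial\sigma)$ is a reduced $(j-1)$-cycle in a union of $j+1$ members. It bounds there, which defines $s(\sigma)$.

Each simplex in $\phi_*s(\sigma)$ lacks some vertex of $\sigma$. Hence $\phi_*s$ has trace zero on every chain group. But $\phi$ is null-homotopic, since $Y$ is contractible. So $\phi_*s$ has trace $1$ on $H_0(N)$ and vanishes on higher homology. This contradicts the Hopf trace formula. ∎

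Together with Lemma 2 and (B2), this gives the following.

**Theorem 3.** *Let $X$ be a variety of dimension $n$ with a model as in (B2), whose dual complex $\Delta$ is simplicial. Then $\operatorname{irr}(X)$ is at least the order of every $n$-bramble in $\Delta$.*

### 5.2 Ball quotients

Let $n\ge2$, and let $F$ be a finite extension of $\mathbb Q_p$ whose residue field has $q$ elements. Let $\Gamma\subset\mathrm{PGL}_{n+1}(F)$ be a torsion-free cocompact lattice. By Mustafin and Kurihara [26, 23], the quotient of Drinfeld's $n$-dimensional space by $\Gamma$ is a smooth projective variety $X_\Gamma$ with ample canonical class. Its complex forms are compact ball quotients, and certain unitary Shimura varieties arise in this way [29]. A subgroup of index $e$ gives an étale cover of degree $e$.

Call $\Gamma$ *small* if it preserves the types of the vertices of the Bruhat–Tits building, and every nontrivial element moves every vertex a distance of at least $3$. Subgroups of finite index in a small lattice are small. By residual finiteness, every $\Gamma$ has a small subgroup of finite index.

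Assume that $\Gamma$ is small. The quotient $\Delta$ of the building by $\Gamma$ is then a simplicial complex with the same links as the building. It is the dual complex of a model of $X_\Gamma$ as in (B2) [26, 23]. We will find an $n$-bramble of linear order in $\Delta$.

Let $\Omega$ be the set of *chambers* ($n$-simplices) of $\Delta$, with the uniform probability measure $\mu$. For a face $\sigma$, let $[\sigma]$ be the set of chambers containing it. Each chamber has one face of each type $I\subseteq\{0,\dots,n\}$. Let $A_I$ be the orthogonal projection of $L^2(\Omega)$ onto the functions that depend only on the face of type $I$. Put
$$\lambda=\max_{I,J}\|A_IA_J-A_{I\cap J}\| .$$
The following estimate is in the spirit of [18]. Implied constants depend only on $n$.

**Lemma 8.** *We have $\lambda=O(q^{-1/2})$.*

*Proof.* Let $\theta=\sqrt q/(q+1)$. We may assume that $n\theta\le1/2$. Let $P_i$ be the projection $A_I$ for the type $I$ that omits only $i$, and put $Q_i=1-P_i$.

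The link of a face of codimension two is a complete bipartite graph or the incidence graph of a projective plane of order $q$. Hence, for $i\ne j$, the operator $P_iP_j$ is within $\theta$ of the projection onto the common range of $P_i$ and $P_j$. It follows that $\|P_iP_j-P_jP_i\|\le2\theta$. Decomposing the two projections into blocks of size at most two, we also get
$$Q_iQ_j+Q_jQ_i\ge-\theta(Q_i+Q_j).$$
So $S=\sum_{i\notin I}Q_i$ satisfies $S^2\ge(1-n\theta)S$, and its nonzero eigenvalues are at least $1/2$. The chambers containing a given face are gallery-connected, so the kernel of $S$ is the range of $A_I$.

Let $\Pi$ be a product of at most $2n+2$ projections in which exactly the $P_i$ with $i\notin I$ occur. Moving $P_i$ to the front shows that $\|Q_i\Pi\|=O(\theta)$. Thus $\|S\Pi\|=O(\theta)$, and so $\|(1-A_I)\Pi\|=O(\theta)$. As $A_I\Pi=A_I$, we obtain $\Pi=A_I+O(\theta)$.

Apply this to $\Pi_I=\prod_{i\notin I}P_i$, to $\Pi_J$, and to $\Pi_I\Pi_J$. The last product involves exactly the $P_i$ with $i\notin I\cap J$. ∎

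Put $\eta=1/(2n+2)$. A nonempty set $\mathcal D\subseteq\Omega$ is *dense* if every nonempty face $\sigma$ satisfies
$$[\sigma]\cap\mathcal D=\emptyset\quad\text{or}\quad\mu([\sigma]\setminus\mathcal D)\le\eta\,\mu[\sigma].$$
Let $B(\mathcal D)$ be the subcomplex generated by $\mathcal D$. Unions of dense sets are dense, and $B(\mathcal D\cup\mathcal D')=B(\mathcal D)\cup B(\mathcal D')$.

**Lemma 9.** *If $\lambda<1/(2n)$, then the complexes $B(\mathcal D)$ with $\mathcal D$ dense form an $n$-bramble.*

*Proof.* It suffices to show that $B=B(\mathcal D)$ has no reduced real cohomology in degrees $0\le r<n$. We follow Garland's method [20].

Orient faces by increasing type. An $r$-cochain $\phi$ on $\Delta$ is a family of functions $\phi_I=A_I\phi_I$ with $|I|=r+1$. Put $\|\phi\|^2=\sum_I\|\phi_I\|^2$. The coboundary and its adjoint are
$$(\mathrm d\phi)_J=\sum_{j\in J}\pm\phi_{J\setminus j},\qquad(\mathrm d^*\phi)_L=\sum_{i\notin L}\pm A_L\phi_{L\cup i}.$$
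Expand $\|\mathrm d\phi\|^2$ and $\|\mathrm d^*\phi\|^2$. The diagonal terms of the first add up to $(n-r)\|\phi\|^2$, and those of the second are nonnegative. An ordered pair $I,I'$ with $|I\cap I'|=r$ contributes $\pm\langle\phi_I,\phi_{I'}\rangle$ to the first and $\mp\langle A_{I\cap I'}\phi_I,\phi_{I'}\rangle$ to the second. The signs are opposite because $\mathrm d^2=0$, so the sum is at most $\lambda\|\phi_I\|\|\phi_{I'}\|$ in absolute value. Each $I$ has $(r+1)(n-r)$ partners $I'$. Therefore
$$\|\mathrm d\phi\|^2+\|\mathrm d^*\phi\|^2\ge(n-r)(1-n\lambda)\|\phi\|^2.\tag{2}$$

Represent a reduced cohomology class of $B$ by a cocycle $\phi$ that is orthogonal to the coboundaries of $B$, where cochains on $B$ are extended by zero. Then $\mathrm d^*\phi=0$ on $\Delta$, and each $(\mathrm d\phi)_J$ vanishes on $\mathcal D$. Density gives $\|\mathbf 1_{\Omega\setminus\mathcal D}\,\phi_I\|^2\le\eta\|\phi_I\|^2$. By the Cauchy–Schwarz inequality,
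$$\|\mathrm d\phi\|^2\le(r+2)(n-r)\,\eta\,\|\phi\|^2\le\tfrac12(n-r)\|\phi\|^2 .$$
Comparing with (2), we find that $\phi=0$. ∎

To bound the order, we use a pruning process. Its graded thresholds are modelled on the fat faces of Evra and Kaufman [19].

**Lemma 10.** *There is an $\varepsilon>0$, depending only on $n$, with the following property. If $\lambda\le\varepsilon$, then every $R_0\subseteq\Omega$ with $\mu(R_0)\le\varepsilon$ is disjoint from some dense set.*

*Proof.* Put $b=2^{n+1}$ and $\eta_j=\eta\,(2b)^{j-n}$ for $0\le j\le n$. Start with $R=R_0$. A face $\sigma$ with $1\le|\sigma|\le n$ vertices is *overfull* if
$$\eta_{|\sigma|}\,\mu[\sigma]<\mu([\sigma]\cap R)<\mu[\sigma].$$
While there is an overfull face, choose one with the fewest vertices and add $[\sigma]$ to $R$. We claim that $\mu(R)\le\eta_0$ throughout. The complement of the final set $R$ is then dense.

The claim holds at the start if $\varepsilon\le\eta_0$. Suppose that it held before each step so far, and consider the moment just after the latest step. Whenever a face $\sigma$ was chosen, every proper face $\tau\subset\sigma$, including the empty one, satisfied
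$$\mu([\tau]\cap R)\le\eta_{|\tau|}\,\mu[\tau].\tag{3}$$
Let $T_I$ be the disjoint union of the sets $[\sigma]$ over the chosen faces of type $I$. Put $t_I=\mu(T_I)$ and $t=\sum_It_I$.

Fix $I$ with $1\le |I|\le n$. For each chosen $\sigma$ of type $I$, consider the part of $[\sigma]$ that was in $R$ just before $\sigma$ was chosen. These parts have total measure at least $\eta_{|I|}t_I$. The set $R_0$ accounts for at most $\mu(R_0)$ of this. The rest comes from earlier faces $\sigma'$, which we distinguish by their type $J$.

- If $J\subseteq I$, then $[\sigma']$ contains $[\sigma]$ or is disjoint from it. The first is impossible as $\sigma$ was overfull, so there is no contribution.
- If $J\supsetneq I$, the total contribution is at most $t_J$.
- Otherwise, put $L=I\cap J$. Let $T'$ be the union of the sets $[\sigma']$ over those chosen $\sigma'$ of type $J$ for which a face of type $I$ with the same $L$-face was chosen later. For each face $\tau$ of type $L$, apply (3) at the last choice of a face of type $I$ containing $\tau$, if there is one. This gives $A_L\mathbf 1_{T'}\le\eta_{|I|-1}$. The total contribution is at most
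$$\langle\mathbf 1_{T_I},\mathbf 1_{T'}\rangle=\langle\mathbf 1_{T_I},A_IA_J\mathbf 1_{T'}\rangle\le\eta_{|I|-1}\,t_I+\lambda t .$$

There are at most $b$ types $J$, and $b\,\eta_{|I|-1}=\eta_{|I|}/2$. Hence
$$\tfrac12\eta_{|I|}\,t_I\le\mu(R_0)+b\lambda t+\sum_{J\supsetneq I}t_J .$$
Downward induction on $|I|$ gives $t\le M(\mu(R_0)+\lambda t)$, where $M$ depends only on $n$. Take $\varepsilon$ with $M\varepsilon\le1/2$ and $(1+2M)\varepsilon\le\eta_0$. Then $\mu(R)\le\mu(R_0)+t\le(1+2M)\mu(R_0)\le\eta_0$, as claimed. ∎

**Theorem 4.** *For every $n\ge2$ there are constants $q_n$ and $c'_n>0$ such that the following hold whenever $q\ge q_n$.*

*(i) If $\Gamma$ is small and $\Delta$ has $v$ vertices, then $\operatorname{irr}(X_\Gamma)\ge c'_nv$.*

*(ii) For every torsion-free cocompact lattice $\Gamma_0\subset\mathrm{PGL}_{n+1}(F)$ there is a constant $c>0$ such that all subgroups $\Gamma$ of finite index satisfy*
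$$c\,[\Gamma_0:\Gamma]\le\operatorname{irr}(X_\Gamma)\le\operatorname{irr}(X_{\Gamma_0})\,[\Gamma_0:\Gamma].$$

*Proof.* By Lemma 8, we can choose $q_n$ so that Lemmas 9 and 10 apply.

For (i), consider a set of at most $\varepsilon v/(n+1)$ points of $\Delta$. For each point, pick a vertex of the smallest face containing it. Let $R_0$ be the set of chambers that contain a picked vertex. All vertices lie in equally many chambers, so each lies in a fraction $(n+1)/v$ of them, and $\mu(R_0)\le\varepsilon$. Lemma 10 gives a dense set $\mathcal D$ disjoint from $R_0$. The complex $B(\mathcal D)$ contains no picked vertex, and hence none of the points. So the bramble of Lemma 9 has order greater than $\varepsilon v/(n+1)$, and Theorem 3 applies.

For (ii), the upper bound comes from the cover $X_\Gamma\to X_{\Gamma_0}$. For the lower bound, fix a small subgroup $\Gamma_1\subseteq\Gamma_0$ of finite index $e$. Then $\Gamma\cap\Gamma_1$ is small. Since $\Gamma_0$ acts freely on the vertices of the building, the quotient by $\Gamma\cap\Gamma_1$ has at least $[\Gamma_0:\Gamma]$ vertices. The cover $X_{\Gamma\cap\Gamma_1}\to X_\Gamma$ has degree at most $e$. By (i),
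$$e\operatorname{irr}(X_\Gamma)\ge\operatorname{irr}(X_{\Gamma\cap\Gamma_1})\ge c'_n\,[\Gamma_0:\Gamma].\qquad∎$$

The canonical volume of $X_\Gamma$ is proportional to $[\Gamma_0:\Gamma]$. Thus, in these towers, the degree of irrationality is bounded above and below by constant multiples of the volume.

## References

1. D. Abramovich. A linear lower bound on the gonality of modular curves. *Int. Math. Res. Not.*, 1996.
2. I. Aidun, F. Dean, R. Morrison, T. Yu, and J. Yuan. Treewidth and gonality of glued grid graphs. *Discrete Appl. Math.* 279, 2020.
3. M. Baker. Specialization of linear systems from curves to graphs. *Algebra Number Theory* 2, 2008.
4. I. Bárány, S. B. Shlosman, and A. Szűcs. On a topological generalization of a theorem of Tverberg. *J. London Math. Soc.* 23, 1981.
5. F. Bastianelli. On symmetric products of curves. *Trans. Amer. Math. Soc.* 364, 2012.
6. F. Bastianelli, P. De Poi, L. Ein, R. Lazarsfeld, and B. Ullery. Measures of irrationality for hypersurfaces of large degree. *Compos. Math.* 153, 2017.
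7. V. G. Berkovich. *Spectral Theory and Analytic Geometry over Non-Archimedean Fields.* AMS, 1990.
8. V. G. Berkovich. Smooth $p$-adic analytic spaces are locally contractible. *Invent. Math.* 137, 1999.
9. P. V. M. Blagojević, F. Frick, and G. M. Ziegler. Tverberg plus constraints. *Bull. London Math. Soc.* 46, 2014.
10. H. L. Bodlaender, J. van Dobben de Bruyn, D. Gijswijt, and H. Smit. Constructing tree decompositions of graphs with bounded gonality. arXiv:2005.05569.
11. Y. Brunebarbe. Increasing hyperbolicity of varieties supporting a variation of Hodge structures with level structures. arXiv:2007.12965.
12. N. Chen and O. Martin. A primer on measures of irrationality. arXiv:2509.03783.
13. N. Chen and O. Martin. Rational maps from products of curves to surfaces with $p_g=q=0$. arXiv:2111.08194.
14. G. Cornelissen, F. Kato, and J. Kool. A combinatorial Li–Yau inequality and rational points on curves. *Math. Ann.* 361, 2015.
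15. P. Deligne and D. Mumford. The irreducibility of the space of curves of given genus. *Publ. Math. IHÉS* 36, 1969.
16. J. van Dobben de Bruyn and D. Gijswijt. Treewidth is a lower bound on graph gonality. *Algebr. Comb.* 3, 2020.
17. D. Dotterrer, T. Kaufman, and U. Wagner. On expansion and topological overlap. arXiv:1506.04558.
18. J. Dymara and T. Januszkiewicz. Cohomology of buildings and their automorphism groups. *Invent. Math.* 150, 2002.
19. S. Evra and T. Kaufman. Bounded degree cosystolic expanders of every dimension. arXiv:1510.00839.
20. H. Garland. $p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups. *Ann. of Math.* 97, 1973.
21. M. Gromov. Singularities, expanders and topology of maps. Part 2. *Geom. Funct. Anal.* 20, 2010.
22. E. Izadi, O. Martin, and J. Zhang. On some birational invariants of symmetric squares of curves. arXiv:2612.00298.
23. A. Kurihara. Construction of $p$-adic unit balls and the Hirzebruch proportionality. *Amer. J. Math.* 102, 1980.
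24. T. T. Moh and W. Heinzer. On the Lüroth semigroup and Weierstrass canonical divisors. *J. Algebra* 77, 1982.
25. L. Montejano. A new topological Helly theorem and some transversal results. *Discrete Comput. Geom.* 52, 2014.
26. G. A. Mustafin. Nonarchimedean uniformization. *Math. USSR Sbornik* 34, 1978.
27. M. Özaydin. Equivariant maps for the symmetric group. Preprint, 1987.
28. P. D. Seymour and R. Thomas. Graph searching and a min-max theorem for tree-width. *J. Combin. Theory Ser. B* 58, 1993.
29. Y. Varshavsky. $p$-adic uniformization of unitary Shimura varieties. *Publ. Math. IHÉS* 87, 1998.
30. A. Yu. Volovikov. On a topological generalization of the Tverberg theorem. *Math. Notes* 59, 1996.
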